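\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Leb}{\mathcal L}
\newcommand{\T}{\mathcal T}
\newcommand{\bw}{\mathbf w}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}
\title[Absolute continuity of projections of Gibbs measures]{Absolute continuity of projections of Gibbs measures on self-conformal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bruce and Jin proved that if the rotation skew product of a conformal iterated function system in $\R^d$ has a dense orbit, then all projections of its Gibbs measures have the expected dimension. We show that, under the same hypothesis, every $k$-dimensional projection of a Gibbs measure of dimension greater than $k$ is absolutely continuous, unless the system consists of similarities of the plane, where this is known to fail. Arbitrary overlaps are allowed and no energy condition is imposed. We also prove that every pinned distance set of such a self-conformal set of dimension greater than one has positive length. In the plane this last result needs no assumption on rotations or non-linearity.
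\end{abstract}

\maketitle

\section{Introduction}

Let $1\le k<d$ be integers and let $\Pi_{d,k}$ denote the orthogonal projections of $\R^d$ onto $k$-dimensional subspaces. For a finite Borel measure $\eta$ put $\dim_H\eta=\inf\{\dim_HA:\eta(A)>0\}$. The theorem of Marstrand \cite{Marstrand} and Mattila \cite{Mattila75}, in its form for measures, makes two assertions about almost every $\pi\in\Pi_{d,k}$:
\[
\dim_H\pi\eta=\min\{k,\dim_H\eta\},\qquad\text{and}\qquad
\pi\eta\ll\Leb^k\ \text{ if }\dim_H\eta>k .
\]
For self-similar measures with dense rotations the first assertion holds for \emph{every} $\pi$, by work of Hochman and Shmerkin \cite{HS} and Falconer and Jin \cite{FJ}. Bruce and Jin \cite{BJ} extended this to Gibbs measures on self-conformal sets. Our subject is the second assertion in the setting of \cite{BJ}.

Here dense rotations are not always enough: Rapaport \cite{Rapaport} found a planar self-similar measure with dense rotations and dimension greater than one which has singular projections. The strongest positive results are recent. Following work of Algom, Rodriguez Hertz and Wang \cite{ARWsmooth} under a spectral gap hypothesis, Jin and Sahlsten \cite{JS} proved absolute continuity of all projections for self-similar measures in $\R^d$, $d\ge3$, with dense rotations and finite $t$-energy for some $t>k$. See \cite{JS2} for Diophantine conditions in the self-similar case. Independently, Algom, Rodriguez Hertz and Wang \cite[Theorem 1.2]{ARW} proved it for Bernoulli measures of dimension greater than one on planar self-conformal sets, provided that the system is not conjugate to a self-similar one. These theorems do not cover Gibbs measures, non-linear systems in dimension $d\ge3$, or non-linear planar systems which are conjugate to self-similar ones. We treat all three.

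Let $\mathcal I=\{f_i\}_{i\in\Lambda}$, $\Lambda=\{1,\dots,m\}$, be an iterated function system (IFS) in $\R^d$. The following hypotheses, taken from \cite{BJ}, are in force throughout.
\begin{itemize}
\item[(A0)] Each $f_i$ is an injective conformal map of a bounded convex open set $U$ into itself, with $f_i'(x)=r_i(x)O_i(x)$, where $r_i(x)>0$ and $O_i(x)\in G:=SO(d)$.
\item[(A1)] $r_i(x)\le r^*<1$ for all $i\in\Lambda$ and $x\in U$.
\end{itemize}
We also suppose that $\mathcal I$ has a compact attractor $K\subset U$. Let $\Phi:\Lambda^\N\to K$ be the coding map, let $\mu$ be the Gibbs measure of a H\"older potential on $\Lambda^\N$, and put
\[
\nu=\Phi\mu .
\]
With $\sigma$ the shift, define $\sigma_\phi(\omega,O)=(\sigma\omega,O\phi(\omega))$ on $\Lambda^\N\times G$, where $\phi(\omega)=O_{\omega_1}(\Phi\sigma\omega)$. The rotation hypothesis of \cite{BJ}, which we assume only where stated, is
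\begin{itemize}
\item[(A2)] $\sigma_\phi$ has a dense orbit.
\end{itemize}
A map $h$ from a neighbourhood of $K$ to $\R^k$ is \emph{non-singular} if $h'$ has rank $k$ on $K$.

\begin{theorem}[Bruce and Jin \cite{BJ}]\label{thm:BJ}
If (A2) holds, then $\dim_Hh\nu=\min\{k,\dim_H\nu\}$ for every non-singular $C^1$ map $h$, and in particular for every $h\in\Pi_{d,k}$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{thm:main}
Assume (A2), and if $d=2$ assume that some $f_i$ is not affine. If $\dim_H\nu>k$, then
\[
\pi\nu\ll\Leb^k\qquad\text{for every }\pi\in\Pi_{d,k}.
\]
\end{theorem}

Neither of the hypotheses added to those of Theorem \ref{thm:BJ} can be dropped. Planar similarities must be excluded by \cite{Rapaport}, and a self-similar set of dimension exactly $k$ with dense rotations has only $\Leb^k$-null projections \cite{Farkas}. For an example, take Rapaport's system and conjugate it by $z\mapsto z+\epsilon z^2$, with $\epsilon\ne0$ small. Theorem \ref{thm:main} says that all the singular projections disappear.

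We call a planar IFS \emph{linearisable} if there is an injective holomorphic $g:U\to\mathbb C$ such that every $g\circ f_i\circ g^{-1}$ is affine. Outside this case we can handle all smooth images.

\begin{theorem}\label{thm:smooth}
Suppose that either $d\ge3$ and (A2) holds, or $d=2$ and $\mathcal I$ is not linearisable. If $\dim_H\nu>k$, then $h\nu\ll\Leb^k$ for every non-singular $C^2$ map $h$ into $\R^k$.
\end{theorem}

For distances and radial projections no planar system has to be excluded.

\begin{theorem}\label{thm:dist}
Suppose that either $d=2$ or (A2) holds, and let $a\in U$. If $\dim_H\nu>1$, then the image of $\nu$ under $x\mapsto|x-a|$ is absolutely continuous. If $\dim_H\nu>d-1$, then its image under $x\mapsto(x-a)/|x-a|$ is absolutely continuous on $S^{d-1}$.
\end{theorem}

Unlike the corresponding corollaries in \cite{BJ}, the statements for sets do not require a Gibbs measure of full dimension.

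\begin{corollary}\label{cor:sets}
If $\mathcal I$ is as in Theorem \ref{thm:main} and $\dim_HK>k$, then $\Leb^k(\pi K)>0$ for every $\pi\in\Pi_{d,k}$. If $\mathcal I$ is as in Theorem \ref{thm:dist} and $\dim_HK>1$, then
\[
\Leb^1\{|x-a|:x\in K\}>0\qquad\text{for every }a\in K.
\]
\end{corollary}

For similarities the first assertion is due to Jin and Sahlsten \cite{JS}. Distance sets of self-similar and self-conformal sets were shown to have \emph{dimension} one in \cite{Orponen,FP,BJ}. A proof of Falconer's conjecture, that the unpinned distance set of a compact set of dimension greater than $d/2$ has positive length, was recently announced in \cite{OpenAI}; see also \cite{BIY}. That statement does not concern a prescribed pin, or dimensions between $1$ and $d/2$.

\begin{remark}
In the plane our proof of Theorem \ref{thm:main} needs (A2) only when $\mathcal I$ is linearisable and repeated logarithmic differentiation of $(g^{-1})'$ leads to a constant, as happens for $g^{-1}=\exp$. We do not know whether (A2) can be removed in that case. We also do not study the regularity of the densities, on which the methods of \cite{JS,ARW} give quantitative information in their settings.
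\end{remark}

We use the scheme common to \cite{JS} and \cite{ARW}. The $L^1$ distance between two smoothings of a projection is invariant under rescaling, and it is small on average over $G$. Equidistribution of the rotations then passes from the average to a given projection. We add three things to this scheme. The first is a stretched exponential equidistribution theorem for position-dependent rotations and Gibbs weights. For $d\ge3$ it rests, as does \cite{JS}, on work of Varj\'u \cite{Varju}; our rotations are not independent, and we exploit the uniformity of his estimate in the measure. The second is an almost sure criterion for absolute continuity in which each cylinder is smoothed at its own scale, so that no renewal theorem is needed. The third concerns linearisable systems, whose rotations may equidistribute arbitrarily slowly. There we use instead the variation in direction of the curved fibres.

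Section \ref{sec:prelim} collects preliminaries, including a reduction of Gibbs measures to independent random words. Section \ref{sec:ac} develops the three ingredients and deduces the theorems.

\section{Preliminaries}\label{sec:prelim}

Positive constants $C,c$ may change from line to line. They may depend on $\mathcal I$, $\mu$ and the maps and exponents under discussion, but never on a word or a scale.

\subsection{Symbolic space and bounded distortion}
For a finite word $w=i_1\cdots i_n$ write $|w|=n$, $f_w=f_{i_1}\circ\dots\circ f_{i_n}$ and $f_w'(x)=r_w(x)O_w(x)$, so that $O_{uw}(x)=O_u(f_wx)O_w(x)$. The cylinder of $w$ is $[w]$, and $w\lambda$ denotes the image of a measure $\lambda$ on $\Lambda^\N$ under $\omega\mapsto w\omega$. Put $r_w=\max_{x\in K}r_w(x)$. Fix $x_*\in K$ and a compact convex set $V\subset U$ with $K$ in its interior. We use the standard distortion estimates (see \cite{BJ}): for all words $w$ and all $x,y\in V$,
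\begin{gather}
C^{-1}r_w\le r_w(x)\le Cr_w,\qquad
C^{-1}r_w|x-y|\le|f_wx-f_wy|\le Cr_w|x-y|,\label{eq:bilip}\\
\|f_w'(x)-f_w'(y)\|\le Cr_w|x-y|,\qquad\|O_w(x)-O_w(y)\|\le C|x-y|.\label{eq:dist}
\end{gather}
In particular $C^{-1}r_ur_w\le r_{uw}\le r_ur_w$ and $r_w\ge c^{|w|}$. By convexity, $f_w$ is $(r^*)^{|w|}$-Lipschitz on $U$. For $\omega\in\Lambda^\N$ and $0<r\le1$, let $\omega[r]$ be the shortest prefix $w$ of $\omega$ with $r_w\le r$. Then $r/C\le r_{\omega[r]}\le r$.

\subsection{Gibbs measures}\label{subsec:gibbs}
We need the following classical facts \cite{Bowen}. The measure $\mu$ is mixing and has full support. There is a positive H\"older function $J$ such that $\mu|_{[i]}=i\bigl(J(i\,\cdot)\mu\bigr)$ for $i\in\Lambda$. There is $C_Q\ge1$ such that, for every word $w$,
\begin{equation}\label{eq:qb}
C_Q^{-1}\mu([w])\,w\mu\le\mu|_{[w]}\le C_Q\,\mu([w])\,w\mu .
\end{equation}
Suppose that $\nu$ has no atoms, $D\supset K$ is open and $Z\subset D$ is a discrete set closed in $D$. By \eqref{eq:qb}, $\nu$ is equivalent to a countable convex combination of measures $f_u\nu$ with $f_u(U)\subset D\setminus Z$. Thus absolute continuity of $h\nu$, or a lower bound on its dimension, may be checked for these maps $h\circ f_u$ separately. We call this \emph{localisation}.

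Regenerative representations of Gibbs measures go back to Lalley \cite{Lalley}. The version we need follows from a standard coupling argument.

\begin{lemma}\label{lem:regen}
There are $\epsilon\in(0,1)$ and numbers $q_w>0$, indexed by all non-empty words, such that $\sum_{|w|=n}q_w=\epsilon(1-\epsilon)^{n-1}$ and $\mu=\sum_wq_w\,w\mu$.
\end{lemma}
\begin{proof}
Give $\Lambda^\N$ the metric $\beta^{|\omega\wedge\omega'|}$, where $\omega\wedge\omega'$ is the longest common prefix and $\beta\in(0,1)$ is such that $\log J$ is Lipschitz, with constant $A_0$ say. Let $\mathcal C_A$ be the set of positive functions whose logarithm is $A$-Lipschitz. Choose $A$ with $A':=\beta(A+A_0)<A$, and then $0<\epsilon<e^{-A'}$ with $A'/(1-\epsilon e^{A'})\le A$.

If $F\in\mathcal C_A$, then $F_i(\omega)=J(i\omega)F(i\omega)$ belongs to $\mathcal C_{A'}$, and $F\mu=\sum_ii(F_i\mu)$. Put $c_i=\epsilon\int F_i\,d\mu$. Then $0<c_i\le\epsilon e^{A'}\min F_i$. The derivative of $t\mapsto\log(e^t-c_i)$ is therefore at most $1/(1-\epsilon e^{A'})$ for $t\ge\log\min F_i$, and so $F_i-c_i\in\mathcal C_A$. We have
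\[
F\mu=\sum_ic_i\,i\mu+\sum_ii\bigl((F_i-c_i)\mu\bigr),\qquad\sum_ic_i=\epsilon\int F\,d\mu .
\]
Start with $F=1$ and apply this decomposition repeatedly to the remainders. After $n$ steps their total mass is $(1-\epsilon)^n$.
\end{proof}

From now on $W_1,W_2,\dots$ are independent random words with law $(q_w)$, and
\[
\bw_n=W_1\cdots W_n,\qquad X=\lim_{n\to\infty}f_{\bw_n}(x_*).
\]
Since $\nu=\sum_wq_wf_w\nu$, the point $X$ has law $\nu$, and its conditional law given $W_1,\dots,W_n$ is $f_{\bw_n}\nu$. We have $|\bw_n|\ge n$, and $|W_n|=O(\log n)$ almost surely.

\subsection{The compact group extension}
Let $\xi$ be the Haar probability measure on $G$. We take two facts from \cite{BJ}. First, (A2) implies that $\sigma_\phi$ is ergodic for $\mu\times\xi$; this is a theorem of Parry \cite{Parry}. Second, if $d=2$ and $O_w$ is an irrational rotation at the fixed point of $f_w$ for some word $w$, then (A2) holds.

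\begin{lemma}\label{lem:iterate}
If $\mathcal I$ satisfies (A2), then so does $\{f_w:|w|=n\}$ for every $n\ge1$.
\end{lemma}
\begin{proof}
As $\mu\times\xi$ has full support, it is enough to prove that $\sigma_\phi^n$ is ergodic. If it is not, then $\sigma_\phi$ has an eigenfunction $\Psi$ whose eigenvalue is an $n$th root of unity other than $1$. By ergodicity $\Psi^n$ is constant. Left translations commute with $\sigma_\phi$, so $\Psi(\omega,O'O)=\chi(O')\Psi(\omega,O)$ almost everywhere, for a continuous character $\chi$ with $\chi^n=1$. Since $G$ is connected, $\chi=1$. Thus $\Psi$ depends only on $\omega$, which contradicts the mixing of $\mu$.
\end{proof}

When $d=2$ the maps are holomorphic, and we put $P_w=f_w''/f_w'$. The Koebe distortion theorem bounds $P_w$ on compact subsets of $U$, uniformly in $w$, and the chain rule gives
\begin{equation}\label{eq:chain}
P_{uw}=(P_u\circ f_w)f_w'+P_w .
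\end{equation}
The next lemma is a form of Dolgopyat's non-integrability condition \cite{Dol98}; compare \cite{ARWgap}.

\begin{lemma}\label{lem:uni}
Suppose that $d=2$, $K$ is infinite and $\mathcal I$ is not linearisable. Then there is $c_1>0$ such that for every $n$ there are words $\alpha,\beta$ of length at least $n$ and $y_0\in K$ with $|P_\alpha(y_0)-P_\beta(y_0)|\ge c_1$.
\end{lemma}
\begin{proof}
Otherwise $P_w$ converges on $K$ as $|w|\to\infty$. By Vitali's theorem it converges locally uniformly on $U$, to $P$ say. Then $(f_w-f_w(x_*))/f_w'(x_*)$ converges locally uniformly to a function $g$ with $g''/g'=P$, and $g$ is injective by Hurwitz's theorem. By \eqref{eq:chain}, $P=(P\circ f_i)f_i'+P_i=(g\circ f_i)''/(g\circ f_i)'$. Hence $g\circ f_i=\lambda_ig+b_i$ for constants $\lambda_i,b_i$, and $\mathcal I$ is linearisable.
\end{proof}

\subsection{Dimension and energy}
If $\dim_H\eta>t$, then for every $M\ge1$,
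\begin{equation}\label{eq:spread}
\lim_{r\to0}\,\sup\{\eta(E):E\text{ is a union of at most }Mr^{-t}\text{ balls of radius }Mr\}=0 .
\end{equation}
Indeed, otherwise there are such sets $E_n$, at scales $r_n\le2^{-n}$, for which $\limsup E_n$ has positive measure, and this set has dimension at most $t$.

The $t$-energy of a measure on $\R^d$ is $I_t(\eta)=\iint|x-y|^{-t}\,d\eta\,d\eta$. For $0<t<d$ it is a constant multiple of $\int|\widehat\eta(\zeta)|^2|\zeta|^{t-d}\,d\zeta$; see \cite{Mattila15}. In the plane write $\pi_e(z)=\langle e,z\rangle$ for $e\in S^1$. We use Falconer's exceptional set estimate \cite{Falconer82} in its form for measures (\cite[Proposition 6.1]{PS}, \cite[Chapter 5]{Mattila15}): if $\eta$ is compactly supported in $\R^2$ and $I_{s'}(\eta)<\infty$, then for $0<t\le1$,
\begin{equation}\label{eq:falconer}
\dim_H\{e\in S^1:\dim_H\pi_e\eta<t\}\le\max\{0,1+t-s'\}.
\end{equation}

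\section{Absolute continuity of projections}\label{sec:ac}

Throughout this section $s=\dim_H\nu>k$.

\subsection{Auxiliary estimates}
We start with a large deviation version of the local entropy averages of \cite{HS}. For $r$ a negative integer power of $2$, let $\mathcal D_n$ be the partition into dyadic cubes of side $r^n$, and let $Q_n(y)\in\mathcal D_n$ be the cube containing $y$.

\begin{lemma}\label{lem:tree}
Let $H:K\to\R^{d'}$ be Lipschitz, let $0<t<t'$, and put $\gamma=(1-t/t')/2$. There are $\epsilon,B>0$, independent of $r$, with the following property. Call a word $w$ \emph{spread} if $(H\circ f_w)\nu$ gives mass at most $\epsilon$ to every union of at most $Br^{-t'}$ balls of radius $Brr_w$. Then for each $n\ge1$, outside a set of $\omega$ of $\mu$-measure at most $2^{-n}$, either more than $\gamma n$ of the words $\omega[r^j]$, $0\le j<n$, are not spread, or
\[
H\nu\bigl(Q_n(H\Phi\omega)\bigr)\le r^{tn}.
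\]
\end{lemma}
\begin{proof}
Call a cube of $\mathcal D_{j+1}$ \emph{heavy} if its $H\nu$-mass is more than $r^{t'}$ times that of its parent. Each cube has at most $r^{-t'}$ heavy children. Write $w_j=\omega[r^j]$. Let $A_j$ be the event that $w_j$ is spread and $H(f_{w_{j+1}}K)$ meets a heavy cube of $\mathcal D_{j+1}$. This event is determined by $w_{j+1}$.

Condition on $w_j$. The set $H(f_{w_j}K)$ has diameter at most $Cr^j$, so it meets at most $Cr^{-t'}$ heavy cubes of $\mathcal D_{j+1}$. On $A_j$ the point $H\Phi\omega$ is within $Cr^{j+1}\le C'rr_{w_j}$ of one of them. If $B$ is large enough, \eqref{eq:qb} now gives $\mu(A_j\mid w_j)\le C_Q\epsilon$. Hence the probability that at least $\gamma n$ of $A_0,\dots,A_{n-1}$ occur is at most $2^n(C_Q\epsilon)^{\gamma n}$, which is at most $2^{-n}$ if $\epsilon$ is small enough.

Suppose that fewer than $\gamma n$ of these events occur, and that at most $\gamma n$ of the $w_j$ are not spread. Then at least $(1-2\gamma)n$ of the cubes $Q_{j+1}(H\Phi\omega)$, $0\le j<n$, are not heavy. So the last one has mass at most $r^{t'(1-2\gamma)n}=r^{tn}$.
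\end{proof}

The following consequence replaces a finite energy hypothesis. For Bernoulli weights it is closely related to the continuity of $L^q$ dimensions at $q=1$; see \cite{SS,ARW}.

\begin{corollary}\label{cor:energy}
Let $0<t_0<s$. For every $M\ge1$ we can write $\nu=\nu'+\nu''$, where $\nu',\nu''\ge0$, $I_{t_0}(\nu')\le CM$ and $\nu''(K)\le CM^{-c}$.
\end{corollary}
\begin{proof}
Take $t_0<t<t'<s$ and let $H$ be the identity. By \eqref{eq:bilip} and \eqref{eq:spread} we can fix $r$ so small that every word is spread. Let $\nu'$ be the restriction of $\nu$ to the set of $y$ with $\nu(Q_n(y))\le r^{tn}$ for all $n\ge n_0$. Lemma \ref{lem:tree} gives $\nu''(K)\le2^{1-n_0}$. Also $\nu'(Q)\le r^{t(n-n_0)}$ for all $n\ge0$ and $Q\in\mathcal D_n$, so $I_{t_0}(\nu')\le Cr^{-tn_0}$. Choose $n_0$ with $r^{-tn_0}$ comparable to $M$.
\end{proof}

Fix a smooth compactly supported probability density $\psi$ on $\R^k$ and put $\psi_\delta(y)=\delta^{-k}\psi(y/\delta)$. For $0<\rho<1$ and a finite measure $\eta$ on $\R^k$, define
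\[
\Omega_\rho(\eta)=\sup\bigl\{\|\eta*(\psi_\delta-\psi_{\delta'})\|_1:\ \delta,\delta'\in[\rho^2,\rho^{1/2}]\bigr\}.
\]
This is subadditive in $\eta$ and is at most $2\eta(\R^k)$. As $\|\nabla\psi_\delta\|_1=C/\delta$, any continuous maps $L,L':K\to\R^k$ satisfy
\begin{equation}\label{eq:perturb}
|\Omega_\rho(L\nu)-\Omega_\rho(L'\nu)|\le C\rho^{-2}\sup_K|L-L'| .
\end{equation}
The next lemma is the Fourier proof of the Marstrand--Mattila theorem, with a rate.

\begin{lemma}\label{lem:marstrand}
Let $C_0\ge1$. Let $A:\R^d\to\R^k$ be linear with its $k$ singular values in $[C_0^{-1},C_0]$, and let $F:K\to\R^d$ be $C_0$-bi-Lipschitz with $F(x_*)=0$. Then
\[
\int_G\Omega_\rho(AOF\nu)\,d\xi(O)\le C\rho^{c}\qquad(0<\rho<1),
\]
where $C$ and $c$ depend on $A$ and $F$ only through $C_0$.
\end{lemma}
\begin{proof}
Fix $k<t<\min\{s,k+2\}$. Decompose $\nu$ by Corollary \ref{cor:energy} with $t_0=t$, and put $\lambda=F\nu'$. Then $I_t(\lambda)\le CM$. For $\delta,\delta'\le\rho^{1/2}$ we have
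\[
|\widehat\psi(\delta\zeta)-\widehat\psi(\delta'\zeta)|^2\le C\min\{1,\rho^{1/2}|\zeta|\}^2\le C(\rho^{1/2}|\zeta|)^{t-k}.
\]
The supports are uniformly bounded, so Cauchy--Schwarz and Plancherel give
\[
\Omega_\rho(AO\lambda)^2\le C\rho^{(t-k)/2}\int_{\R^k}|\widehat\lambda(O^TA^T\zeta)|^2|\zeta|^{t-k}\,d\zeta .
\]
Let $S(R)$ be the mean of $|\widehat\lambda|^2$ on the sphere of radius $R$ in $\R^d$. Averaging over $O$ replaces $|\widehat\lambda(O^TA^T\zeta)|^2$ by $S(|A^T\zeta|)$. In polar coordinates the resulting integral is at most $C\int_0^\infty S(R)R^{t-1}\,dR=C'I_t(\lambda)$. The integral in the statement is therefore at most $CM^{-c}+CM^{1/2}\rho^{(t-k)/4}$. Take $M=\rho^{-(t-k)/4}$.
\end{proof}

\subsection{Equidistribution of the rotations}
In this subsection $\mathcal I$ satisfies the hypotheses of Theorem \ref{thm:smooth}. Let $\tau$ be a non-trivial irreducible unitary representation of $G$, and let $b=b_\tau$ be $2$ plus the norm of its highest weight. Then $\Lip(\tau)\le Cb$. For a continuous function $v$ from $K$ to the space of $\tau$, put
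\[
\T v(z)=\E\bigl[\tau(O_{W_1}(z))^{-1}v(f_{W_1}z)\bigr].
\]
The chain rule gives $\T^nv(z)=\E[\tau(O_{\bw_n}(z))^{-1}v(f_{\bw_n}z)]$. Hence $\|\T v\|_\infty\le\|v\|_\infty$, and by \eqref{eq:dist} there is $C_2\ge1$, independent of $\tau$ and $n$, with
\begin{equation}\label{eq:LY}
\Lip(\T^nv)\le C_2b\|v\|_\infty+(r^*)^n\Lip(v).
\end{equation}

For $d\ge3$ the group $G$ is connected and semisimple, and we use Varj\'u's theorem \cite[Theorem 6]{Varju}. It provides $c,b_0>0$, depending only on $G$, such that for \emph{every} probability measure $\kappa$ on $G$ and every $\tau$ as above,
\begin{equation}\label{eq:varju}
1-\Bigl\|\int\tau\,d\kappa\Bigr\|\ge\frac{c}{\log^2b_\tau}\,\min_{\tau'}\Bigl(1-\Bigl\|\int\tau'\,d\kappa\Bigr\|\Bigr).
\end{equation}
The minimum is over the finitely many non-trivial irreducible $\tau'$ with $b_{\tau'}\le b_0$. Estimates of this kind were first applied to compact group extensions by Dolgopyat \cite{Dol02}.

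\begin{lemma}\label{lem:gap}
There are $C,c>0$ such that for each $\tau$ there is an integer $1\le\ell\le C\log b$ with
\[
\bigl\|\E\,\tau(O_{u\bw_\ell}(z))\bigr\|\le1-\frac{c}{\log^2b}\qquad\text{for all words $u$ and all }z\in K.
\]
\end{lemma}
\begin{proof}
\emph{The case $d\ge3$.} We first fix $\tau$ and show that $\|\T^nv\|_\infty\to0$ for every Lipschitz $v$. These norms decrease to a limit $\Theta$. By \eqref{eq:LY} a subsequence of $\T^nv$ converges uniformly to some $v_0$, and $v_j=\T^jv_0$ has norm $\Theta$ for all $j\ge0$.

Let $j\ge1$. For each $z$, the vector $v_j(z)$ is an average, with positive weights, of the vectors $\tau(O_w(z))^{-1}v_{j-1}(f_wz)$, where $w$ runs over all non-empty words. Choose $z$ with $|v_j(z)|=\Theta$. Since the points $f_wz$ are dense in $K$, we find that $|v_{j-1}|\equiv\Theta$. This holds for every $j\ge1$, so strict convexity of the norm yields
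\[
\tau(O_w(z))^{-1}v_{j-1}(f_wz)=v_j(z)\qquad(j\ge1,\ z\in K,\ |w|\ge1).
\]
Apply this once to a word of length two, and then to its two letters in turn. We obtain $v_1=v_2$, and hence $v_1(f_iz)=\tau(O_i(z))v_1(z)$ for all $i\in\Lambda$. This says that the continuous function $(\omega,O)\mapsto\tau(O)v_1(\Phi\omega)$ is $\sigma_\phi$-invariant. By (A2) it is constant, so the values of $v_1$ are $G$-invariant vectors. Thus $v_1=0$ and $\Theta=0$.

As $\T$ does not increase norms, the convergence is uniform on compact sets of Lipschitz functions in the supremum norm. The functions $v_{u,e}(y)=\tau(O_u(y))^{-1}e$, with $u$ a word and $|e|=1$, lie in such a set by \eqref{eq:dist}, and
\[
\E\,\tau(O_{u\bw_\ell}(z))^{-1}e=\T^\ell v_{u,e}(z).
\]
So there is one $\ell$ such that $\|\E\,\tau'(O_{u\bw_\ell}(z))\|\le1/2$ for all $u$, all $z$ and all non-trivial $\tau'$ with $b_{\tau'}\le b_0$. Apply \eqref{eq:varju} to the law of $O_{u\bw_\ell}(z)$.

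\emph{The case $d=2$.} Here $\tau(e^{i\theta})=e^{ij\theta}$ with $j\ne0$. Let $\theta_w$ be a continuous branch of $\arg f_w'$ on $U$, so that $|\nabla\theta_w-\nabla\theta_{w'}|=|P_w-P_{w'}|$. By Lemma \ref{lem:uni} and \eqref{eq:chain} we can fix long words $\alpha\ne\beta$ and $y_0\in K$ such that
\[
H_u=\theta_{u\alpha}-\theta_{u\beta}
\]
satisfies $|\nabla H_u(y_0)|\ge c_1/2$ for every $u$. The first and second derivatives of $H_u$ are bounded on $V$, uniformly in $u$. So there is a word $w_0$ with $f_{w_0}(U)\subset V$ such that $|\nabla H_u|\ge c_1/4$ on $f_{w_0}(U)$ for every $u$.

Consider the functions $H_{u,w}=r_w^{-1}(H_u\circ f_w-H_u(f_wx_*))$, where $w$ begins with $w_0$. They are bounded in $C^2(V)$ and their gradients are bounded below. Their closure in $C^1(V)$ is therefore a compact set of functions without critical points. If $H$ is in this closure, its level sets are $\nu$-null because $s>1$. So $H\nu$ has no atoms, and $|\int e^{itH}\,d\nu|<1$ for $t\ne0$. By compactness, for each $t_1>0$ there is $c>0$ with
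\[
\Bigl|\int e^{itH_{u,w}}\,d\nu\Bigr|\le1-c\qquad(t_1\le|t|\le1).
\]
Partition $[w_0]$ into the cylinders of the words $w=\omega[r_{w_0}/2|j|]$. For these words $t_1\le|j|r_w\le1$, with $t_1>0$ independent of $j$. By \eqref{eq:qb}, $\nu\ge C_Q^{-1}\sum_w\mu([w])f_w\nu$. Consequently, for all $j\ne0$ and all $u$,
\[
\Bigl|\int e^{ijH_u}\,d\nu\Bigr|\le1-cC_Q^{-1}\mu([w_0])=:1-2c_2 .
\]
Let $Y=f_{W_2\cdots W_\ell}(z)$. This point is within $C(r^*)^{\ell}$ of a point with law $\nu$. So $|\E e^{ijH_u(Y)}|\le1-c_2$ if $\ell=\lceil C\log b\rceil$ with $C$ large. Put $q=\min\{q_\alpha,q_\beta\}$. Conditioning on $W_2,\dots,W_\ell$ and pairing the values $\alpha$ and $\beta$ of $W_1$, we get
\[
\bigl|\E e^{ij\theta_{u\bw_\ell}(z)}\bigr|\le1-2q+q\,\E\bigl|1+e^{ijH_u(Y)}\bigr|\le1-2q+q\sqrt{4-2c_2}.
\]
The right side is a constant less than $1$.
\end{proof}

\begin{proposition}\label{prop:equi}
Let $\Psi:K\times G\to\R$ satisfy $\|\Psi\|_\infty\le M$ and $\Lip(\Psi)\le M$. Then for all $z\in K$ and $n\ge1$,
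\[
\E\,\Psi\bigl(f_{\bw_n}z,O_{\bw_n}(z)\bigr)\le\sup_{x\in K}\int_G\Psi(x,O)\,d\xi(O)+CM\exp(-n^{1/5}/2).
\]
\end{proposition}
\begin{proof}
Fix $\tau$, take $\ell$ from Lemma \ref{lem:gap}, and put $\epsilon_b=c/\log^2b\le1$. In the formula for $\T^{N+\ell}v(z)$, condition on $u=\bw_N$ and replace $v(f_{\bw_{N+\ell}}z)$ by $v(f_ux_*)$. The lemma gives
\[
\|\T^{N+\ell}v\|_\infty\le(1-\epsilon_b)\|v\|_\infty+C(r^*)^N\Lip(v).
\]
Take $N=\lceil C\log b\rceil$ with $C$ large. By this inequality and \eqref{eq:LY}, $\T^{N+\ell}$ contracts the norm $\max\{\|v\|_\infty,\Lip(v)/(4C_2b)\}$ by the factor $1-\epsilon_b/2$. Hence
\begin{equation}\label{eq:decay}
\|\T^nv\|_\infty\le2\exp(-cn/\log^3b)\max\{\|v\|_\infty,\Lip(v)\}.
\end{equation}

We may assume that $M=1$. Put $B=\exp(n^{1/5})$ and convolve $\Psi$ in its second variable with the heat kernel of $G$ at time $1/B$. This changes $\Psi$ by at most $CB^{-1/2}$ and produces the function
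\[
\int_G\Psi(x,\cdot)\,d\xi+\sum_{\tau}e^{-\lambda_\tau/B}(\dim\tau)\operatorname{tr}\bigl(\tau(O)^{-1}\widehat\Psi(x,\tau)\bigr),
\qquad\widehat\Psi(x,\tau)=\int_G\Psi(x,\cdot)\,\tau\,d\xi .
\]
The sum is over non-trivial irreducible representations, and the Laplace eigenvalues satisfy $\lambda_\tau\ge cb_\tau^2$. Apply \eqref{eq:decay} to the columns of $\widehat\Psi(\cdot,\tau)$. The expectation of the sum at $(f_{\bw_n}z,O_{\bw_n}(z))$ has modulus at most
\[
2\sum_\tau(\dim\tau)^2\exp\bigl(-cb_\tau^2/B-cn/\log^3b_\tau\bigr).
\]
By Weyl's dimension formula, $\sum_{b_\tau\le R}(\dim\tau)^2\le CR^{\dim G}$. So the terms with $b_\tau\le B$ contribute at most $CB^{\dim G}\exp(-cn^{2/5})$, and the others at most $Ce^{-cB}$. Both bounds are $O(B^{-1/2})$.
\end{proof}

\subsection{A summability criterion}
The criterion below holds for any IFS satisfying (A0) and (A1). Put
\[
\rho_n=\exp(-n^{1/6}).
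\]

\begin{proposition}\label{prop:crit}
Let $h:K\to\R^k$ be continuous. Suppose that there are random points $y_n\in\R^k$, random numbers $\kappa_n\in[C^{-1},C]$ and random continuous maps $L_n:K\to\R^k$ such that, almost surely,
\begin{equation}\label{eq:approx}
\sup_K|h\circ f_{\bw_n}-y_n-\kappa_nr_{\bw_n}L_n|\le C(r^*)^{n/2}r_{\bw_n}\quad(n\ge2)
\end{equation}
and $\sum_n\Omega_{\rho_n}(L_n\nu)<\infty$. Then $h\nu\ll\Leb^k$.
\end{proposition}
\begin{proof}
Let $\mathcal F_n$ be generated by $W_1,\dots,W_n$. The conditional law of $h(X)$ given $\mathcal F_n$ is $\eta_n=hf_{\bw_n}\nu$. Put $\delta_n=\rho_nr_{\bw_n}$ for $n\ge0$, and
\[
D_n=\|\eta_n*(\psi_{\delta_n}-\psi_{\delta_{n-1}})\|_1\le2\qquad(n\ge1).
\]
These variables are $\mathcal F_n$-measurable. Translating by $-y_n$ and dividing by $\kappa_nr_{\bw_n}$ does not change $D_n$. It turns the two smoothing scales into $\rho_n/\kappa_n$ and $\rho_{n-1}r_{\bw_{n-1}}/(\kappa_nr_{\bw_n})$. Almost surely both are within a factor $n^{O(1)}$ of $\rho_n$, because $|W_n|=O(\log n)$. So they lie in $[\rho_n^2,\rho_n^{1/2}]$ for large $n$, and then \eqref{eq:perturb} and \eqref{eq:approx} give
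\[
D_n\le\Omega_{\rho_n}(L_n\nu)+C\rho_n^{-2}(r^*)^{n/2}.
\]
Thus $\sum_nD_n<\infty$ almost surely.

Fix $M$ and consider the stopping time $T=\inf\{n:D_1+\dots+D_n>M\}$. Let $Z$ have density $\psi$ and be independent of all the $W_n$. The random vector $h(X)+\delta_{n\wedge T}Z$ has density $F_n=\E[\eta_{n\wedge T}*\psi_{\delta_{n\wedge T}}]$. The event $\{T\ge n\}$ and the scale $\delta_{n-1}$ are $\mathcal F_{n-1}$-measurable, and $\E[\eta_n\mid\mathcal F_{n-1}]=\eta_{n-1}$. Therefore
\[
F_n-F_{n-1}=\E\bigl[\mathbf 1_{\{T\ge n\}}\,\eta_n*(\psi_{\delta_n}-\psi_{\delta_{n-1}})\bigr],
\qquad
\sum_n\|F_n-F_{n-1}\|_1\le\E\sum_{n\le T}D_n\le M+2 .
\]
So $F_n$ converges in $L^1$, and the almost sure limit $h(X)+\delta_TZ$, where $\delta_\infty=0$, has a density. If $\Leb^k(E)=0$, it follows that $\mathbb P(h(X)\in E,\ T=\infty)=0$. Finally, $\mathbb P(T=\infty)\to1$ as $M\to\infty$.
\end{proof}

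\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Write $\bw_n=uu'$, where $u=\bw_{\lfloor n/2\rfloor}$ and $u'$ is the product of the remaining $W_j$. Put $z=f_{u'}x_*$ and $F=(f_{u'}-z)/r_{u'}$. The maps $F$ are uniformly bi-Lipschitz on $K$ by \eqref{eq:bilip}. By \eqref{eq:dist} and Taylor's theorem, for $y\in K$,
\[
h(f_{\bw_n}y)=h(f_uz)+r_u(z)r_{u'}\,h'(f_uz)O_u(z)F(y)+O(r_ur_{u'}^2).
\]
Since $r_{u'}\le(r^*)^{n/2}$, this is \eqref{eq:approx} with $\kappa_n=r_u(z)r_{u'}/r_{\bw_n}$ and $L_n=h'(f_uz)O_u(z)F$.

Condition on $u'$, which fixes $z$ and $F$ and is independent of $u$. Define
\[
\Psi(x,O)=\Omega_{\rho_n}(h'(x)OF\nu).
\]
Then $0\le\Psi\le2$, and $\Lip(\Psi)\le C\rho_n^{-2}$ by \eqref{eq:perturb}. As $h$ is non-singular, Lemma \ref{lem:marstrand} gives $\int\Psi(x,O)\,d\xi(O)\le C\rho_n^c$, uniformly in $x\in K$ and $u'$. Proposition \ref{prop:equi} now yields
\[
\E\,\Omega_{\rho_n}(L_n\nu)=\E\,\Psi(f_uz,O_u(z))\le C\rho_n^c+C\rho_n^{-2}\exp(-cn^{1/5}).
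\]
This is summable in $n$, so Proposition \ref{prop:crit} applies.
\end{proof}

\subsection{Curved images of planar self-similar sets}
In this subsection $d=2$, $k=1$ and $f_i(z)=\lambda_iz+b_i$, acting on a disc $U$. Write $\lambda_w$ for the derivative of $f_w$, so that $r_w=|\lambda_w|$. Let $H$ be a non-singular real $C^2$ function, and let $\vartheta_H=\nabla H/|\nabla H|:K\to S^1$ be its direction map. For $x\in f_wK$ and $y\in K$, Taylor's theorem gives
\begin{equation}\label{eq:taylor}
H(f_wy)=H(f_wx_*)+|\nabla H(x)|\,r_w\,\pi_e(y-x_*)+O(r_w^2),\qquad e=\vartheta_H(x)\overline{\lambda_w}/|\lambda_w| .
\end{equation}

\begin{lemma}\label{lem:direction}
If $\dim_H\vartheta_H\nu=1$, then $H\nu\ll\Leb^1$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:taylor} with $w=\bw_n$ and $x=X$. This gives \eqref{eq:approx} with $L_n=\pi_{e_n}$, where $e_n=\vartheta_H(X)\overline{\lambda_{\bw_n}}/|\lambda_{\bw_n}|$. Put $\Psi_n(e)=\Omega_{\rho_n}(\pi_e\nu)$. By Lemma \ref{lem:marstrand} and \eqref{eq:perturb} there is $c\in(0,1)$ with $\int_{S^1}\Psi_n\le C\rho_n^c$ and $\Lip(\Psi_n)\le C\rho_n^{-2}$.

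Let $E_n=\{\Psi_n>2\rho_n^{c/2}\}$. For large $n$, any arc of length at most $\rho_n^3$ which meets $E_n$ lies in $\{\Psi_n>\rho_n^{c/2}\}$, a set of length at most $C\rho_n^{c/2}$. So $E_n$ is covered by $C\rho_n^{c/2-3}$ arcs of length $\rho_n^3$. The set $R_n=\{\lambda_w/|\lambda_w|:|w|\le n^2\}$ has at most $(n^2+1)^m$ elements, because multiplication is commutative. For $t>1-c/6$ we have
\[
\sum_n(n^2+1)^m\rho_n^{c/2-3+3t}<\infty .
\]
Hence $\limsup_nR_nE_n$ has dimension less than $1$, and almost surely it does not contain $\vartheta_H(X)$. Also $|\bw_n|\le n^2$ for large $n$, almost surely. Thus $e_n\notin E_n$ for large $n$, so $\sum_n\Psi_n(e_n)<\infty$ and Proposition \ref{prop:crit} applies.
\end{proof}

We shall verify the hypothesis by regarding the direction map as a curved projection in its own right.

\begin{lemma}\label{lem:gain}
If (A2) holds, then $\dim_HH\nu=1$. In all cases,
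\[
\dim_HH\nu\ge\min\{1,\dim_H\vartheta_H\nu+s-1\}.
\]
\end{lemma}
\begin{proof}
The first assertion is a case of Theorem \ref{thm:BJ}. So assume that (A2) fails. Then the numbers $\lambda_i/|\lambda_i|$ are roots of unity, and they generate a finite group $R$. As $H$ is non-singular, $\dim_H(K\cap H^{-1}E)\le\dim_HE+1$ for every $E\subset\R$, which gives $\dim_HH\nu\ge s-1$. We may therefore assume that $\Gamma=\dim_H\vartheta_H\nu>0$.

Fix $0<t<t'<t''<\min\{1,\Gamma+s-1\}$, and then $s'<s$ with $1+t''-s'<\Gamma$. Let $\mathcal E=\{e:\dim_H\pi_e\nu<t''\}$. If $e\in\mathcal E$, then $\dim_H\pi_e\nu'<t''$ for one of the measures $\nu'$ given by Corollary \ref{cor:energy} with $t_0=s'$ and $M\in\N$. So \eqref{eq:falconer} gives $\dim_HR\mathcal E<\Gamma$, and $\vartheta_H(\Phi\omega)\notin R\mathcal E$ for $\mu$-almost every $\omega$.

Fix such an $\omega$, and apply \eqref{eq:spread}, with exponent $t'$, to the finitely many measures $\pi_e\nu$ with $e\in R\,\vartheta_H(\Phi\omega)$. For $w=\omega[r^j]$ with $j\ge1$, the error in \eqref{eq:taylor}, with $x=\Phi\omega$, is $O(rr_w)$. It follows that if $r$ is small enough, depending on $\omega$, then all these words are spread in the sense of Lemma \ref{lem:tree}. Apply that lemma and the Borel--Cantelli lemma for each of the countably many $r$. We conclude that for $H\nu$-almost every $y$ there is $r$ such that $H\nu(Q_n(y))\le r^{tn}$ for all large $n$. The mass distribution principle gives $\dim_HH\nu\ge t$.
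\end{proof}

\begin{proposition}\label{prop:tower}
Let $p$ be a non-constant meromorphic function on a connected open set $D\supset K$. Let $h$ be a smooth function on $D$ minus the poles of $p$, with values in $\R$ or $\R/2\pi\mathbb Z$, such that $\nabla h=\overline p$. Put $p_0=p$ and $p_{j+1}=p_j'/p_j$. If (A2) holds, or if no $p_j$ is constant, then $h\nu$ is absolutely continuous.
\end{proposition}
\begin{proof}
For $p_j\not\equiv0$, let $\Gamma_j$ be the dimension of the image of $\nu$ under $p_j/|p_j|$. Suppose that $p_j$ is not constant, and let $u$ be a word such that $f_u(U)\subset D$ contains no zero or pole of $p_j$ or $p_{j+1}$. A branch $H$ of $\arg(p_j\circ f_u)$ on $U$ has gradient
\[
\nabla H=i\,\overline{\lambda_u\,p_{j+1}\circ f_u}\ne0 .
\]
Since $f_u\nu\ll\nu$, we have $\dim_H\vartheta_H\nu\ge\Gamma_{j+1}$. Now use Lemma \ref{lem:gain} and localisation. Under (A2) we get $\Gamma_0=1$. If no $p_j$ is constant, we get
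\[
\Gamma_j\ge\min\{1,\Gamma_{j+1}+s-1\}\qquad\text{for every }j\ge0.
\]
Then $\Gamma_0\ge\min\{1,j(s-1)\}$ for every $j$, so again $\Gamma_0=1$.

Finally, let $f_u(U)\subset D$ avoid the zeros and poles of $p$, and let $H$ be a real-valued lift of $h\circ f_u$. Then $\nabla H=\overline{\lambda_u\,p\circ f_u}$, so $\dim_H\vartheta_H\nu\ge\Gamma_0=1$. Lemma \ref{lem:direction} and localisation complete the proof.
\end{proof}

\subsection{Projection theorems}
Suppose that $d=2$ and $\mathcal I$ is linearised by $g$, with $g\circ f_i=\lambda_ig+b_i$. Then $\lambda_i$ is the derivative of $f_i$ at its fixed point, so $0<|\lambda_i|<1$. The maps $z\mapsto\lambda_iz+b_i$ satisfy (A0) and (A1) on a large disc. Their attractor is $g(K)$, and the image of $\mu$ under their coding map is $g\nu$, which has dimension $s$. Since $f_i'=\lambda_i\,g'/(g'\circ f_i)$, the homeomorphism
\[
(\omega,O)\mapsto\bigl(\omega,\,O\,|g'(\Phi\omega)|/g'(\Phi\omega)\bigr)
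\]
conjugates the two skew products. So (A2) holds for both systems or for neither. We apply Proposition \ref{prop:tower} to the affine system, with $D=g(U)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:smooth} we may assume that $d=2$ and $\mathcal I$ is linearised by $g$. As some $f_i$ is not affine, neither is $g$. For $e\in S^1$ we have $\pi_e\nu=h(g\nu)$, where $h=\operatorname{Re}(\overline e\,g^{-1})$. The gradient of $h$ is $\overline p$, where $p=\overline e\,(g^{-1})'$ is not constant. So Proposition \ref{prop:tower} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dist}]
Away from $a$ the two maps are smooth submersions. In the cases covered by Theorem \ref{thm:smooth}, the result therefore follows by localisation, using charts on $S^{d-1}$.

Otherwise $d=2$ and $\mathcal I$ is linearised by some $g$, possibly the identity. It is enough to consider the images of $g\nu$ under $\log|g^{-1}-a|$ and $\arg(g^{-1}-a)$. Their gradients are $\overline p$ and $\overline{-ip}$, where $p=(g^{-1})'/(g^{-1}-a)$. This function has a pole at $g(a)\in D$. The logarithmic derivative of a function with a pole has a pole at the same point. Hence no $p_j$ is constant, and Proposition \ref{prop:tower} applies.
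\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sets}]
The hypotheses on $\mathcal I$ pass to each iterate $\{f_w:|w|=n\}$. For (A2) this is Lemma \ref{lem:iterate}. Also, when $d=2$, if the $n$-fold composition of $f_i$ is affine then $f_i$ commutes with an affine contraction; expanding at their common fixed point shows that $f_i$ is affine. So it suffices to show that if $\dim_HK>k$, then some iterate has a Bernoulli measure with positive weights whose image on $K$ has dimension greater than $k$. Such a measure is Gibbs.

Fix $k<t<t'<\dim_HK$. For small $r$, the set $K$ contains at least $r^{-t'}$ points which are $Cr$-separated. The words $\omega[r]$ for codings $\omega$ of these points have $O(\log(1/r))$ possible lengths. We thus obtain a set $S$ of at least $r^{-t}$ words, of a common length $n$, such that $r_w\ge r/C$ for $w\in S$ and the sets $f_wK$ are at distance at least $r$ from each other.

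Choose blocks of length $n$ independently, uniformly from $S$ with probability $1-\epsilon$ and uniformly from $\Lambda^n$ with probability $\epsilon$. Condition on the positions and values of the blocks of the second kind. Almost surely, each admissible string of $j$ blocks has conditional probability at most $r^{t(1-\epsilon)j+o(j)}$. Two different admissible strings first differ in a block from $S$. So by \eqref{eq:bilip} their images of $K$ are at distance at least $(r/C)^{j+1}c^{n(\epsilon j+o(j))}$. Almost every conditional measure on $K$, and hence their average, therefore has dimension at least
\[
\frac{t(1-\epsilon)\log(1/r)}{\log(C/r)+\epsilon n\log(1/c)} .
\]
This exceeds $k$ if we choose first $r$ and then $\epsilon$ small enough.
\end{proof}

\end{document}
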